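\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hch}{\widehat{\mathrm{ch}}}
\begin{document}

\title{\textbf{Differential characters and the moduli of flat connections on K\"ahler manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $M$ be a compact K\"ahler manifold and $G$ a complex reductive group. An integral invariant polynomial of degree $r$ defines Chern-Simons maps $\chi^{k}\colon H_{2r-k-1}(M)\times H_{k}(\mathcal{F}/\mathcal{G})\to\C/\Z$, $k<r-1$, on the homology of the moduli space of flat connections. Reznikov's theorem says that $\chi^{0}$ is torsion. We prove that every $\chi^{k}$ is real, that $\chi^{1}$ is torsion, and that every $\chi^{k}$ is torsion for bundles of rank at most three. Along the way we establish two global properties of the character variety of an arbitrary compact K\"ahler manifold: its cohomology is of Hodge-Tate type, and its irreducible components are rationally connected. A polynomial formula for the number of irreducible representations of a K\"ahler group over finite fields is also obtained.
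\end{abstract}

\section{Introduction}

The characteristic forms of a flat connection vanish, and so its Chern-Simons differential characters are cohomology classes with coefficients in $\C/\Z$. On a compact K\"ahler manifold $M$ these classes are torsion whenever the invariant polynomial $p$ has degree $r\geq2$. This was conjectured by Bloch for projective manifolds and proved by Reznikov \cite{Re}. Castrill\'on L\'opez and Ferreiro P\'erez \cite{CF} attached secondary invariants to cycles in the moduli space $\mathcal{F}/\mathcal{G}$ of flat connections, and obtained maps
\begin{equation*}
\chi^{k}\colon H_{2r-k-1}(M)\times H_{k}(\mathcal{F}/\mathcal{G})\to\C/\Z,\qquad k<r-1,
\end{equation*}
of which $\chi^{0}$ is the classical one (see also \cite{BC,DK,Iy}). In this paper we extend Reznikov's theorem to these maps. For every compact K\"ahler manifold, and every connected structure group that is compact or complex reductive, we prove that
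\begin{equation*}
\chi^{k}(c,s)\in\R/\Z\quad\text{for all }k<r-1,\qquad\qquad\chi^{1}(c,s)\in\Q/\Z\quad\text{for }r\geq3
\end{equation*}
(Theorems \ref{real} and \ref{torsion}). The second statement means that the flat line bundles over the moduli space constructed in \cite{CF} have finite holonomy. For vector bundles of rank at most three we prove that $\chi^{k}$ is torsion for all $p$ and all $k<r-1$ (Theorem \ref{lowrank}). In higher rank we do not decide whether $\chi^{k}$ is torsion for $k\geq2$.

The maps $\chi^{k}$ were introduced in order to learn about the moduli space itself, and in this direction we obtain three results of independent interest. Let $\Gamma$ be the fundamental group of a compact K\"ahler manifold, $G$ a complex reductive group and $\cM=\mathrm{Hom}(\Gamma,G)/\!/G$.
\begin{itemize}
\item The real mixed Hodge structures on $H^{\bullet}(\cM)$, $H_{c}^{\bullet}(\cM)$ and $H^{\bullet}(\mathrm{Hom}(\Gamma,G))$ are direct sums of Tate structures $\R(-i)$ (Theorem \ref{tate}).
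\item In large characteristic, the number of absolutely irreducible representations of $\Gamma$ of a given dimension over $\mathbb{F}_{q}$ is a polynomial in $q$, whose coefficients depend only on a Frobenius class in a fixed number field (Theorem \ref{count}).
\item Every irreducible component of $\cM$ is rationally connected (Theorem \ref{rc}).
\end{itemize}
The statements on $\cM$ also hold for its cohomology jump loci.

For a general finitely presented group nothing of the kind is true, since arbitrary affine varieties over $\Q$ occur as open subsets of character varieties \cite{KaM}. The classical restriction for K\"ahler groups is local: the singularities at semisimple representations are quadratic \cite{GM,Si1}. Global results are available when $M$ is a curve. The Hodge-Tate property was proved for twisted and generic character varieties of $GL_{N}$ in \cite{HRV,Sh,Me}, the representation variety in $GL_{N}$ is rational \cite{RBC}, and the weight filtration for reductive groups is the subject of \cite{Su}. In higher dimension the cohomology has been described for abelian varieties and for nilpotent fundamental groups \cite{BKU,BF}. Here we assume nothing about $M$ beyond the K\"ahler condition. Reznikov's theorem has been extended in another direction, to a single logarithmic connection, in \cite{IS}.

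We describe the method. The circle acts on $\cM$ by rotating the Higgs field, and $-1$ acts as the antiholomorphic involution defined by a compact form of $G$. These facts are due to Hitchin and Simpson \cite{Hi,Si1}. Thus an antiholomorphic involution is isotopic to the identity, and this forces both the Hodge filtration and the maps $\chi^{k}$ to be real. (For $k=0$, a proof of reality by non-abelian Hodge theory is given in \cite{Kor}.) Each circle orbit extends to a holomorphic curve $\C^{\ast}\to\cM$, which comes from a twistor line of the hyperk\"ahler structure \cite{Hi,Fu,Si2}. These curves have exponential growth. An averaging argument in the style of Nevanlinna theory shows that this growth leaves no room for positivity in the bundles of differential forms of a compactification, and rational connectedness follows. Finally, rational connectedness allows us to move any loop of flat connections into a chain of rational curves. Over such curves the relevant $K$-groups are built from those of number fields, and Borel's theorem can be applied as in \cite{Re}.

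Throughout, $M$ is a connected compact K\"ahler manifold and $\Gamma=\pi_{1}(M,m_{0})$. The group $G\subset GL_{N}(\C)$ is connected, reductive and stable under $\tau(g)=(g^{\ast})^{-1}$, and $K=G\cap U(N)$. Varieties are reduced but may be reducible. A map of complex varieties is anti-regular if it is a morphism to the conjugate variety.

\section{Preliminaries}

\subsection{Characters of families of flat connections}

A choice of $n$ generators of $\Gamma$ embeds $R=\mathrm{Hom}(\Gamma,G)$ in $G^{n}$. We denote by $\pi\colon R\to\cM$ the quotient map, by $O_{x}$ the closed orbit over $x\in\cM$, and by $\cR=EG\times_{G}R\simeq EK\times_{K}R$ the homotopy quotient. The orbit of $\rho$ is closed if and only if $\rho$ is semisimple on $\C^{N}$. The formula $\sigma(\rho)=\tau\circ\rho$ defines an anti-regular involution of $R$ that commutes with $K$ and descends to $\cM$.

Let $p$ be an integral invariant polynomial of degree $r$ on the Lie algebra of $K$, extended holomorphically to $\mathfrak{g}$, and let $\Upsilon\in H^{2r}(BG,\Z)$ be a compatible class. There is a unique natural way of assigning to each $G$-connection $A$ a character $\chi_{A}\colon Z_{2r-1}\to\C/\Z$ with curvature $p(F_{A})$ and class $\Upsilon$, and it is multiplicative in $(p,\Upsilon)$ (see \cite{CS}). The construction also applies to piecewise smooth connections on finite complexes and to simplicial manifolds \cite{DHZ}. By uniqueness,
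\begin{equation}
\chi_{\tau A}=\overline{\chi_{A}}.\label{conj}
\end{equation}

A family with parameter space $S$ is a connection $A$ on a bundle over $M\times S$ that is flat on each slice $M\times\{s\}$. Its curvature has no component of bidegree $(2,0)$, so $p(F_{A})$ has degree at least $r$ along $S$. The same holds for the transgression form of two families that agree on the slices. Hence, for $k<r-1$, the number
\begin{equation*}
\chi^{k}(c,s)=\chi_{A}(c\times s),\qquad c\in Z_{2r-k-1}(M),\ s\in Z_{k}(S),
\end{equation*}
depends only on the flat connections and on the homology classes of $c$ and $s$ \cite[Section 4]{CF}. This does not use the K\"ahler condition, and $M$ could be any finite complex. The universal family gives
\begin{equation}
\chi^{k}\colon H_{2r-k-1}(M)\times H_{k}(\cR)\to\C/\Z,\qquad k<r-1.\label{univ}
\end{equation}
Let $\mathcal{F}$ be the space of flat connections on a $G$-bundle or a $K$-bundle, and $\mathcal{G}$ a group of gauge transformations acting freely. Holonomy gives a map $\mathcal{F}/\mathcal{G}\to\cR$, and the homology map of \cite{CF} is the pull-back of (\ref{univ}). It therefore suffices to study (\ref{univ}).

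\begin{remark}
Since $R$ is singular, the chains in (\ref{univ}) are taken on a smooth simplicial resolution, as in \cite{De}. Any two resolutions are dominated by a third. Hence $\chi^{k}$ is independent of this choice, and it is compatible with pull-back by any morphism of varieties $T\to R$.
\end{remark}

\subsection{Harmonic reductions}

We recall the following facts from \cite{Co} and \cite[Sections 1 and 2]{Si1}. A representation $\rho$ is semisimple if and only if there is a $\rho$-equivariant harmonic map $\widetilde{M}\to G/K$. Such maps minimize the energy. Two of them are at constant distance, and differ by an element of the stabilizer $G_{\rho}$. A harmonic map reduces the flat bundle to $K$, and the flat connection splits as $D+\theta+\theta^{\ast}$, where $D=\partial+\bar{\partial}$ is a $K$-connection and $\theta$ has type $(1,0)$. The operators
\begin{equation*}
D^{\prime\prime}=\bar{\partial}+\theta,\qquad D^{\prime}=\partial+\theta^{\ast}
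\end{equation*}
have square zero, anticommute and satisfy the K\"ahler identities. In particular they have the same Laplacian $\Delta$, and the connections
\begin{equation*}
\nabla_{\lambda}=D+\lambda^{-1}\theta+\lambda\theta^{\ast},\qquad\lambda\in\C^{\ast},
\end{equation*}
are flat. We denote their holonomies by $\rho_{\lambda}$, and we put $\Phi_{\lambda}(x)=\Phi(x,\lambda)=\pi(\rho_{\lambda})$ for $x=\pi(\rho)$. The map $\Phi\colon\cM\times\C^{\ast}\to\cM$ is well defined and holomorphic in $\lambda$, and $\Phi_{1}$ is the identity.

Consider forms with values in an associated vector bundle. Multiplying the forms of type $(a,b)$ by $\lambda^{a}$ turns $\nabla_{\lambda}$ into $D^{\prime\prime}+\lambda D^{\prime}$, whose Laplacian is $(1+|\lambda|^{2})\Delta$. This rescaling, followed by the projection $\mathbf{H}$ onto the space $\cH^{i}$ of harmonic forms, gives an isomorphism
\begin{equation}
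H^{i}(M,\nabla_{\lambda})\simeq\cH^{i}.\label{hodge}
\end{equation}

\begin{lemma}
\label{stab}For every $\lambda\in\C^{\ast}$ the representation $\rho_{\lambda}$ is semisimple, and its stabilizer is $G_{\rho}$. If the frame at $m_{0}$ lies in the harmonic reduction, then $G_{\rho}$ is $\tau$-stable.
\end{lemma}

\begin{proof}
Let $E$ be the bundle associated to $\C^{N}$. By (\ref{hodge}) and a comparison of types, a section of an associated bundle is $\nabla_{\lambda}$-flat if and only if it is killed by $D$, $\theta$ and $\theta^{\ast}$. So the algebra of flat endomorphisms of $E$ is independent of $\lambda$ and closed under adjoints. This proves the assertions on stabilizers.

Let $E^{\prime}\subset E$ be a $\nabla_{\lambda}$-flat subbundle of rank $j$. A flat connection of rank one is the sum of a unitary flat connection and a real harmonic $1$-form. Since $\lambda^{-1}+\bar{\lambda}\neq0$, it is therefore the connection $\nabla_{\lambda}$ of some harmonic line bundle. Let $L$ be this line bundle for $\Lambda^{j}E^{\prime}$. The inclusion is a flat section of $L^{-1}\otimes\Lambda^{j}E$, so $E^{\prime}$ is preserved by $D$, $\theta$ and $\theta^{\ast}$. Its orthogonal complement is then preserved as well.
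\end{proof}

\section{The circle action}

Let $\cN\subset R$ be the set of those $\rho$ that admit an equivariant harmonic map $u_{\rho}$ sending the base point of $\widetilde{M}$ to $eK$. This map is unique. We also use the Kempf-Ness set of $R$ (see \cite{Sch}). It is proper over $\cM$, and it meets each fibre of $\pi$ in one $K$-orbit, whose inclusion in $O_{x}$ is a homotopy equivalence. By a theorem of Neeman and Schwarz, $R$ deformation retracts onto it preserving the fibres of $\pi$.

The next result is due to Simpson for projective $M$. We give the proof in order to cover all K\"ahler manifolds.

\begin{proposition}
\label{circle}The map $\cN\to\cM$ is proper and surjective, and its fibres are $K$-orbits. The maps $\rho\mapsto\rho_{\lambda}$ and $\Phi_{\lambda}$, for $|\lambda|=1$, define continuous actions of the circle on $\cN$ and $\cM$. The first commutes with $K$, and in both $-1$ acts as $\sigma$.
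\end{proposition}

\begin{proof}
Surjectivity is the existence of harmonic maps. If $\rho$ and $\rho^{\prime}=g\rho g^{-1}$ lie in $\cN$, then $g^{-1}u_{\rho^{\prime}}=hu_{\rho}$ for some $h\in G_{\rho}$, and so $gh\in K$.

Let $\rho_{j}\in\cN$ be a sequence lying over a compact subset of $\cM$. Their orbits meet a fixed compact subset of the Kempf-Ness set. The minimal energy is invariant under conjugation and locally bounded on $R$, so the maps $u_{\rho_{j}}$ have bounded energy. As $G/K$ has non-positive curvature, the Bochner formula bounds their first derivatives, and elliptic regularity bounds the higher ones. Thus a subsequence of $(\rho_{j},u_{\rho_{j}})$ converges, smoothly on compact sets, to a pair $(\rho,u_{\rho})$. This proves properness. By uniqueness it also proves that $u_{\rho}$, and hence $\rho_{\lambda}$, depends continuously on $\rho\in\cN$.

For $|\lambda|=1$ the given reduction is harmonic for $\nabla_{\lambda}$, with $\theta$ replaced by $\lambda^{-1}\theta$. So we have an action on $\cN$, which descends to $\cM=\cN/K$. Finally $\nabla_{-1}=D-\theta-\theta^{\ast}=\tau\nabla_{1}$.
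\end{proof}

\begin{proposition}
\label{trivial}For every abelian group $\Lambda$, the involution $\sigma$ acts as the identity on $H^{\bullet}(R,\Lambda)$ and on $H^{\bullet}(\cR,\Lambda)$. Moreover, the sequence
\begin{equation}
0\to H^{1}(\cM,\Lambda)\to H^{1}(R,\Lambda)\to\prod_{x\in\cM}H^{1}(O_{x},\Lambda)\label{leray}
\end{equation}
is exact.
\end{proposition}

\begin{proof}
By the properties of the Kempf-Ness set, restriction identifies the stalk at $x$ of the $i$-th direct image of $\Lambda$ under $\pi$ with $H^{i}(O_{x},\Lambda)$. The orbits are connected, so the Leray spectral sequence gives (\ref{leray}).

For $\rho\in\cN$ the stabilizer is $\tau$-stable by Lemma \ref{stab}, and hence $K\rho\subset G\rho$ is a homotopy equivalence. Since $\cN\to\cM$ is proper, restriction from $R$ to $\cN$ is an isomorphism on all direct images. It is therefore an isomorphism on sheaf cohomology, and also on $K$-equivariant cohomology. On $\cN$ the map $\sigma$ is equivariantly homotopic to the identity by Proposition \ref{circle}.
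\end{proof}

We say that a locally closed subvariety of $\cM$ is \emph{invariant} if it is preserved by the circle. The locus of irreducible representations is invariant by Lemma \ref{stab}. By (\ref{hodge}), so are the jump loci $\{x:\dim H^{i}(M,V_{x})\geq l\}$, where $V_{x}$ is the semisimple local system defined by $x$ and a representation $V$ of $G$. The irreducible components of an invariant subvariety are invariant. Indeed, the circle acts trivially on Borel-Moore homology, so it preserves the support of the fundamental class of each component of maximal dimension. We remove these components and repeat the argument.

\section{The cohomology of the moduli space and the homology map}

\subsection{Mixed Hodge structures}

\begin{lemma}
\label{crit}Suppose that an anti-regular automorphism of a variety $Y$ acts as the identity on $H=H^{m}(Y,\R)$ or on $H=H_{c}^{m}(Y,\R)$. Then $H$ is a direct sum of Hodge structures $\R(-i)$. The same holds for the cohomology of a simplicial variety.
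\end{lemma}

\begin{proof}
The conjugate variety has the same weight filtration $W$, and its Hodge filtration is $\bar{F}$. Functoriality \cite{De} gives $F=\bar{F}$. On $\mathrm{Gr}_{a+b}^{W}$ we then have $H^{a,b}=F^{a}\cap F^{b}=H^{b,a}$, so this space vanishes unless $a=b$. It follows that $H_{\C}=\bigoplus_{i}F^{i}\cap W_{2i}$, and the summands are defined over $\R$.
\end{proof}

\begin{theorem}
\label{tate}Let $Y\subset\cM$ be an invariant subvariety, for instance $\cM$ or one of its irreducible components. The real mixed Hodge structures $H^{\bullet}(Y)$, $H_{c}^{\bullet}(Y)$, $H^{\bullet}(R)$ and $H^{\bullet}(\cR)$ are direct sums of Tate structures $\R(-i)$.
\end{theorem}

\begin{proof}
On $Y$ the involution $\sigma$ is isotopic to the identity by Proposition \ref{circle}. For $R$ and $\cR$ we use Proposition \ref{trivial}. In each case Lemma \ref{crit} applies.
\end{proof}

\subsection{Representations over finite fields}

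\begin{theorem}
\label{count}For every $N$ there are a finite Galois extension $F/\Q$ and class functions $a_{0},\ldots,a_{d}\colon\mathrm{Gal}(F/\Q)\to\Z$ with the following property. If $q$ is a power of a sufficiently large prime, the number of isomorphism classes of absolutely irreducible representations $\Gamma\to GL_{N}(\mathbb{F}_{q})$ is
\begin{equation*}
\sum_{i=0}^{d}a_{i}(\mathrm{Fr}_{q})\,q^{i}.
\end{equation*}
\end{theorem}

\begin{proof}
These classes are the $\mathbb{F}_{q}$-points of a scheme $Y$ of finite type over $\Z$, whose complex points form the irreducible locus of $\cM$ for $G=GL_{N}$. By \cite{GN} there is a bounded complex $Y_{\bullet}$ of smooth projective varieties over $\Q$, with linear combinations of morphisms as differentials, such that the complex $H^{w}(Y_{\bullet})$ computes $\mathrm{Gr}_{w}^{W}H_{c}^{\bullet}(Y)$. Fix an auxiliary prime $\ell$. In large characteristic we have
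\begin{equation*}
\#Y(\mathbb{F}_{q})=\sum_{w}(-1)^{w}t_{w}(q),\qquad t_{w}(q)=\sum_{j}(-1)^{j}\,\mathrm{tr}\big(\mathrm{Fr}_{q}\mid H^{w}(Y_{j,\Qb},\Q_{\ell})\big).
\end{equation*}
The numbers $t_{w}(q)$ are integers bounded by $Cq^{w/2}$ \cite{Weil}, and they can also be computed in crystalline cohomology \cite{KM}.

By Theorem \ref{tate} the complex $H^{w}(Y_{\bullet})$ is acyclic for odd $w$, and then $t_{w}=0$. For $w=2i$ its crystalline version is a complex in the abelian category of weakly admissible filtered $\varphi$-modules \cite{Fa}. By Theorem \ref{tate} again, the Hodge filtration of its cohomology jumps only at $i$. Hence all the Frobenius slopes of this cohomology equal $i$, and $q^{i}$ divides $t_{2i}(q)$.

Let $a_{i}$ be the character of the virtual Galois representation $\sum_{j}(-1)^{j}H^{2i}(Y_{j,\Qb},\Q_{\ell}(i))$. We have shown that its values $t_{2i}(q)/q^{i}$ at Frobenius elements lie in a finite set of integers. By continuity and Chebotarev's theorem all its values lie in that set. So $a_{i}$ is locally constant and factors through a finite quotient.
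\end{proof}

\subsection{The imaginary part of the homology map}

\begin{theorem}
\label{real}For every $p$ and every $k<r-1$, the map $\chi^{k}$ takes values in $\R/\Z$.
\end{theorem}

\begin{proof}
Regard $\chi^{k}(c,\cdot)$ as an element of $H^{k}(\cR,\C/\Z)$. The pull-back of the universal family by $\sigma$ is its image under $\tau$. By (\ref{conj}), $\sigma^{\ast}\chi^{k}(c,\cdot)$ is the complex conjugate of $\chi^{k}(c,\cdot)$. By Proposition \ref{trivial} the two classes are equal.
\end{proof}

\section{Rational connectedness of the moduli space}

In this section $X\subset\cM$ is a closed irreducible invariant subvariety of dimension $d>0$.

\subsection{Twistor curves}

By Luna's slice theorem \cite{Lu}, $G^{n}/\!/G$ is a finite union of smooth locally closed strata, indexed by the conjugacy class of the stabilizer of the closed orbit. Let $\Sigma$ be the stratum containing the general point of $X$, and $H$ the corresponding stabilizer. The points of $G^{n}$ with closed orbit and stabilizer $H$ form a manifold $\Sigma^{\prime}$, which is a principal $N_{G}(H)/H$-bundle over $\Sigma$. For a smooth curve in $\Sigma^{\prime}\cap R$, the velocity of its image in $\Sigma$ is identified with its class in $H^{1}(\Gamma,\mathfrak{g})$.

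Let $X^{\circ}$ be the Zariski open set of smooth points of $X\cap\Sigma$ at which $\dim H^{1}(\Gamma,\mathfrak{g})$ takes its generic value. Let $\widehat{X}\supset X^{\circ}$ be the smooth locus of the normalization of $X\cap\Sigma$, and $J$ its complex structure. The next lemma contains what we need of the hyperk\"ahler geometry of \cite{Hi,Fu,Si2}.

\begin{lemma}
\label{twistor}The set $X^{\circ}$ is invariant, and $\Phi$ lifts to a smooth map $X^{\circ}\times\C^{\ast}\to\widehat{X}$ for which every $\Phi_{\lambda}$ is a local diffeomorphism. Each point of $X^{\circ}$ has a neighbourhood $U$ with a Riemannian metric $g$ such that:
\begin{enumerate}
\item[(a)] the complex structures $J_{\lambda}=\Phi_{\lambda}^{\ast}J$ are $g$-orthogonal, and extend to a smooth family parametrized by $\lambda\in\mathbb{P}^{1}$;
\item[(b)] the bundle $\Phi^{\ast}T\widehat{X}$ over $U\times\C^{\ast}$ has a smooth complex frame $\xi_{1},\ldots,\xi_{d}$, holomorphic in $\lambda$, with $|d\Phi_{\lambda}^{-1}\xi_{j}|_{g}^{2}=(1+|\lambda|^{2})^{-1}$;
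\item[(c)] every regular function $f$ on $X$ satisfies $\log|f\circ\Phi|\leq C_{f}(|\lambda|+|\lambda|^{-1})$ on $U\times\C^{\ast}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a holomorphic section $x\mapsto\rho_{x}\in\Sigma^{\prime}\cap R$ near $x_{0}\in X^{\circ}$. We first check that the harmonic reductions can be chosen smoothly in $x$. At $x_{0}$ the linearization of the tension field is a multiple of $\Delta$, acting on Hermitian sections of the adjoint bundle. Its kernel $\mathfrak{h}^{+}$ is the Hermitian part of the Lie algebra of $H$. The implicit function theorem gives a smooth family of reductions whose tension lies in $\mathfrak{h}^{+}$. The group $H$ commutes with every $\rho_{x}$ and preserves the energy, so the tension is orthogonal to the $H$-orbit of the reduction. The tangent space of this orbit contains a subspace close to $\mathfrak{h}^{+}$. Hence the tension vanishes for $x$ near $x_{0}$.

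After a smooth family of gauge transformations we may keep the $K$-bundle fixed, with $D$ and $\theta$ depending smoothly on $x$. By Lemma \ref{stab}, $\Phi$ is then a smooth map into $\Sigma$. Its image lies in $X$, because this is so for $|\lambda|=1$ and $\Phi$ is holomorphic in $\lambda$. Gronwall's inequality for the parallel transport of $\nabla_{\lambda}$ gives (c).

On $1$-forms with values in the adjoint bundle put $\jmath(\alpha)=(\alpha^{1,0})^{\ast}-(\alpha^{0,1})^{\ast}$. This is an antilinear isometry with $\jmath^{2}=-1$. It extends to forms of all degrees so as to interchange $D^{\prime}$ and $D^{\prime\prime}$ up to sign, and so it commutes with $\mathbf{H}$. Thus $i$ and $\jmath$ make $\cH^{1}$ a quaternionic Hermitian space. The derivatives along a real vector $u\in T_{x}X^{\circ}$ satisfy $\dot{D}^{\prime}=\jmath\dot{D}^{\prime\prime}$. Put $a(u)=\mathbf{H}\dot{D}^{\prime\prime}$. This is smooth in $x$, since $\dim\cH^{1}$ is constant. Under (\ref{hodge}) we have
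\begin{equation}
d\Phi_{\lambda}(u)=\mathbf{H}(\dot{D}^{\prime\prime}+\lambda\d{}\dot{D}^{\prime})=(1+\lambda\jmath)\,a(u).\label{der}
\end{equation}
Taking $\lambda=1$ shows that $a$ is injective. The quaternion $1+\lambda\jmath$ multiplies lengths by $(1+|\lambda|^{2})^{1/2}$, so every $\Phi_{\lambda}$ is an immersion.

A real submanifold of dimension $2d$ contained in $X$ has complex tangent spaces on a dense subset, hence everywhere. So $\Phi_{\lambda}$ maps a neighbourhood of $x$ onto a smooth local branch of $X$. There are finitely many branches through a point, and by continuity this branch is locally independent of $\lambda$. This gives the lift to $\widehat{X}$. For $|\lambda|=1$ the map $\Phi_{\lambda}$ is a homeomorphism of $X$, so there is only one branch. Together with (\ref{hodge}), this shows that $X^{\circ}$ is invariant.

Let $W=a(T_{x}X^{\circ})$. We have just seen that $(1+\lambda\jmath)W$ is a complex subspace for all $\lambda\neq0$. Letting $\lambda\to0$ shows that $W$ is complex. Taking $\lambda=1$ shows that $W$ is stable under $(1+\jmath)^{-1}i(1+\jmath)=-\jmath i$. Hence $W$ is quaternionic. Identify $T_{x}X^{\circ}$ with $W$, and let $g$ be the induced metric. By (\ref{der}),
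\begin{equation*}
J_{\lambda}=(1+\lambda\jmath)^{-1}i(1+\lambda\jmath)=\frac{1-|\lambda|^{2}-2\lambda\jmath}{1+|\lambda|^{2}}\,i,
\end{equation*}
which proves (a). Finally let $w_{1},\ldots,w_{d}$ be a smooth unitary frame of $(W,i)$, and put
\begin{equation*}
\xi_{j}=\tfrac{1}{2}\big(d\Phi_{\lambda}(w_{j})-J\,d\Phi_{\lambda}(iw_{j})\big).
\end{equation*}
Both terms are holomorphic in $\lambda$, because $\Phi$ is. By (\ref{der}), $\xi_{j}$ corresponds to $w_{j}$ under (\ref{hodge}). Thus $d\Phi_{\lambda}^{-1}\xi_{j}=(1+\lambda\jmath)^{-1}w_{j}$, and (b) follows.
\end{proof}

\subsection{Positive currents}

Let $\overline{X}$ be a smooth projective compactification of $\widehat{X}$, and $\omega$ the Fubini-Study form of a projective embedding. Take $U$ as in Lemma \ref{twistor}, and a smooth function $\eta\geq0$ of integral one supported in a closed ball $Q\subset U$. For a function $f$ on $U\times\C^{\ast}$ and $t>0$ we write
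\begin{equation*}
\langle f\rangle_{t}=\int_{U}\int_{0}^{1}\eta(x)\,f(x,te^{2\pi i\vartheta})\,d\vartheta\,d\mathrm{vol}_{g}.
\end{equation*}
The norm $|d\Phi_{\lambda}|$ is taken with respect to $g$ and $\omega$. The letter $C$ denotes constants independent of $\lambda$ and $t$.

\begin{lemma}
\label{energy}We have $\langle|d\Phi_{\lambda}|^{2}\rangle_{t}\leq C(t+t^{-1})$ for all $t>0$.
\end{lemma}

\begin{proof}
After clearing denominators, the embedding is $[f_{0}:\cdots:f_{l}]$ with the $f_{j}$ regular on $X$. The function $\psi=\log\sum|f_{j}|^{2}$ is plurisubharmonic on $\widehat{X}$, and $dd^{c}\psi\geq\omega$ as currents. Let $\beta_{\lambda}$ be the fundamental form of $(g,J_{\lambda})$, and $d_{\lambda}^{c}$ the operator defined by $J_{\lambda}$. As $\Phi_{\lambda}$ is $J_{\lambda}$-holomorphic,
\begin{align*}
\int_{U}\eta\,|d\Phi_{\lambda}|^{2}\,d\mathrm{vol}_{g} & =C\int_{U}\eta\,\Phi_{\lambda}^{\ast}\omega\wedge\beta_{\lambda}^{d-1}\\
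& \leq C\int_{U}(\psi\circ\Phi_{\lambda})\,dd_{\lambda}^{c}(\eta\beta_{\lambda}^{d-1})\leq C\int_{Q}|\psi\circ\Phi_{\lambda}|\,d\mathrm{vol}_{g}.
\end{align*}
The last constant is uniform in $\lambda$ by Lemma \ref{twistor}(a).

By Lemma \ref{twistor}(c), $\psi\circ\Phi\leq C(t+t^{-1})$ on $Q\times\{|\lambda|=t\}$. The mean of $\psi\circ\Phi$ over this set is finite, since the $\Phi_{\lambda}$ are local diffeomorphisms. It is convex in $\log t$, since $\psi\circ\Phi$ is subharmonic in $\lambda$. So it is at least $-C(1+|\log t|)$. Hence the mean of $|\psi\circ\Phi|$ is at most $C(t+t^{-1})$.
\end{proof}

\begin{proposition}
\label{flat}Let $\cL$ be a line bundle on $\overline{X}$ with a non-zero morphism $\alpha\colon\cL\to\Omega_{\overline{X}}^{m}$, $m\geq1$. Then every closed positive current $\Theta$ in the class $c_{1}(\cL)$ vanishes on $X^{\circ}$.
\end{proposition}

\begin{proof}
The current is the curvature of a singular Hermitian metric on $\cL$. For a local generator $s$ write $|s|^{2}=e^{-\varphi}$, so that $\varphi$ is plurisubharmonic and $\Theta=dd^{c}\varphi$. On $U\times\C^{\ast}$ consider
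\begin{equation}
v=\varphi\circ\Phi+\log\sum_{j_{1}<\cdots<j_{m}}|\alpha(s)(\xi_{j_{1}},\ldots,\xi_{j_{m}})|^{2}.\label{v}
\end{equation}
This is independent of $s$. Both terms are subharmonic in $\lambda$ and locally integrable in $x$, locally uniformly in $\lambda$. Hence $\langle v\rangle_{t}$ is a finite convex function of $\log t$.

Since $\overline{X}$ is compact and $\varphi$ is locally bounded above, Lemma \ref{twistor}(b) gives
\begin{equation*}
v\leq m\log\frac{|d\Phi_{\lambda}|^{2}}{1+|\lambda|^{2}}+C.
\end{equation*}
By concavity of the logarithm and Lemma \ref{energy},
\begin{equation*}
\langle v\rangle_{t}\leq m\log\frac{t+t^{-1}}{1+t^{2}}+C=-m\log t+C.
\end{equation*}
A convex function on $\R$ that is bounded above is constant. Therefore $\langle v\rangle_{t}$ is affine in $\log t$, and the positive measure $\eta\,\partial_{\lambda}\partial_{\bar{\lambda}}v$ vanishes. The same is then true for each term of (\ref{v}). As $U$ and $\eta$ were arbitrary,
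\begin{equation*}
\partial_{\lambda}\partial_{\bar{\lambda}}(\varphi\circ\Phi)=0\qquad\text{on }X^{\circ}\times\C^{\ast}.
\end{equation*}

Near $\lambda=1$ we use $y=\Phi(x,\lambda)$ and $\lambda$ as coordinates, and write $\partial_{\lambda}\Phi=V(y,\lambda)$. The equation becomes
\begin{equation*}
\sum_{j,l}\varphi_{j\bar{l}}(y)\,V^{j}(y,\lambda)\,\overline{V^{l}(y,\lambda)}=0.
\end{equation*}
The left side is a measure in $y$ that depends continuously on $\lambda$, so it vanishes at $\lambda=1$. Since $\Theta$ is positive, the Cauchy-Schwarz inequality shows that its contractions with $V(\cdot,1)$ and $\overline{V}(\cdot,1)$ vanish. The generator of the circle action is $iV(\cdot,1)-i\overline{V}(\cdot,1)$, and $\Theta$ is closed. By Cartan's formula, $\Theta|_{X^{\circ}}$ is invariant under the circle. In particular $\Theta=\sigma^{\ast}\Theta$ on $X^{\circ}$. But $\sigma$ is antiholomorphic, so $\sigma^{\ast}\Theta=-dd^{c}(\varphi\circ\sigma)\leq0$.
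\end{proof}

We use the following criterion of Campana, Demailly and Peternell \cite[Theorem 1.1]{CDP}: a projective manifold is rationally connected if and only if no invertible subsheaf of $\Omega^{m}$, $m\geq1$, is pseudo-effective.

\begin{theorem}
\label{rc}Every closed irreducible invariant subvariety $X\subset\cM$ has a rationally connected smooth projective model. In particular this holds for the irreducible components of $\cM$ and of its cohomology jump loci.
\end{theorem}

\begin{proof}
We may assume $d>0$. Let $X^{\prime}\to X^{\circ}$ be a connected finite \'etale cover. We claim that a smooth compactification of $X^{\prime}$ has no non-zero holomorphic $m$-forms for $m\geq1$. The isotopy $\Phi_{\exp(it)}$, $0\leq t\leq\pi$, lifts to $X^{\prime}$. It ends at a homeomorphism covering $\sigma$, which is anti-regular by the Riemann existence theorem. By Lemma \ref{crit} the cohomology of $X^{\prime}$ is of Hodge-Tate type. A non-zero holomorphic $m$-form on the compactification would give a non-zero class of type $(m,0)$ in $\mathrm{Gr}_{m}^{W}H^{m}(X^{\prime})$ (see \cite{De}). This proves the claim. In particular $\mathrm{Pic}^{0}(\overline{X})=0$.

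Suppose that $\cL\subset\Omega_{\overline{X}}^{m}$, $m\geq1$, is pseudo-effective. By Proposition \ref{flat}, $c_{1}(\cL)$ contains a closed positive current supported on $\overline{X}\setminus X^{\circ}$. Such a current is a combination $\sum b_{j}[D_{j}]$, with $b_{j}\geq0$, of the divisorial components of this set. The linear equation $c_{1}(\cL)=\sum b_{j}[D_{j}]$ is defined over $\Q$, so it also has a non-negative rational solution. As $\mathrm{Pic}^{0}(\overline{X})=0$, some positive power $\cL^{l}$ has a global section without zeros on $X^{\circ}$.

The $l$-th roots of this section form a finite \'etale cover of $X^{\circ}$. Let $X^{\prime}$ be a connected component, and $\overline{X}^{\prime}$ a smooth compactification mapping to $\overline{X}$. The tautological section of the pull-back of $\cL$ extends to $\overline{X}^{\prime}$, because its $l$-th power does. Its image is a non-zero holomorphic $m$-form on $\overline{X}^{\prime}$, contrary to the claim.
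\end{proof}

\section{Low dimensional cases}

We now work modulo $\Q$. Then $\chi^{k}$ does not depend on $\Upsilon$ and is $\Q$-linear in $p$. The space $H^{2r}(BG,\Q)$ is spanned by the classes $\mathrm{ch}_{r}$ of representations of $G$, because it is spanned by the Weyl group averages of $r$-th powers of weights. So, in order to prove that $\chi^{0}$ and $\chi^{1}$ are torsion, we may assume that $G=GL_{N}$ and $p=\mathrm{ch}_{r}$. We do this in the next two subsections, and we denote the corresponding $\C/\Q$-valued character by $\hch_{r}$. The total character is additive for direct sums and multiplicative for tensor products \cite[Section 4]{CS}.

\subsection{First order characters and number fields}

We use three facts from algebraic $K$-theory.
\begin{enumerate}
\item[(K1)] For a commutative ring $A$, direct sum makes $H_{\bullet}(GL(A),\Q)$ the free graded commutative algebra on its primitive part $\bigoplus_{j>0}K_{j}(A)_{\Q}$. The map $g\mapsto g^{\oplus l}$ multiplies a product of $e$ primitive classes by $l^{e}$.
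\item[(K2)] Let $F$ be a number field. Then $K_{2i}(F)_{\Q}=0$ for $i\geq1$. For $i\geq2$, an element $x\in K_{2i-1}(F)_{\Q}$ is zero if $\hch_{i}(\iota x)$ is real for every embedding $\iota\colon F\to\C$. This is Borel's theorem \cite{Bo}, as $\mathrm{Im}\,\hch_{i}$ is a non-zero multiple of the Borel class \cite{DHZ}.
\item[(K3)] If $P\in F[t]$ splits over $F$, then $K_{j}(F[t,1/P])=K_{j}(F)\oplus\bigoplus_{P(a)=0}K_{j-1}(F)\cdot\{t-a\}$ (see \cite{Qu}).
\end{enumerate}
By additivity $\hch_{r}$ vanishes on products in $H_{\bullet}(GL(F),\Q)$. Hence (K1) and (K2) give, for $r\geq2$ and $z\in H_{2r-1}(GL(F))$,
\begin{equation}
\hch_{r}(\iota z)\text{ is real for all }\iota\quad\Longrightarrow\quad\hch_{r}(\iota z)=0\text{ for all }\iota.\label{borel}
\end{equation}
Every connected component of $R$ has an algebraic point. So Theorem \ref{real} and (\ref{borel}) show that $\chi^{0}$ is torsion. This is Reznikov's theorem, and (\ref{borel}) is the arithmetic step of his proof.

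\subsection{Second order characters}

Let $r\geq3$ and $c\in Z_{2r-2}(M)$. A \emph{rational arc} in a variety over $\Qb$ is a morphism from $\mathrm{Spec}\,\Qb[t,1/P]$, where $P(0)P(1)\neq0$, together with a smooth path from $0$ to $1$ in $\C\setminus P^{-1}(0)$. A \emph{rational loop} is a cyclic sequence of rational arcs, each ending where the next begins.

\begin{proposition}
\label{loop}If $s$ is a rational loop in $R$, then $\chi^{1}(c,s)=0$ in $\C/\Q$.
\end{proposition}

\begin{proof}
The arcs are given by representations $\rho_{j}\colon\Gamma\to GL_{N}(A_{j})$ with $\rho_{j}(1)=\rho_{j+1}(0)$. Here $A_{j}=F[t,1/P_{j}]$, and $F\subset\C$ is a number field over which all the $P_{j}$ split.

We first show that $\rho_{j\ast}c\in H_{2r-2}(GL(A_{j}),\Q)$ is decomposable. Fix an embedding $\iota$ and a loop $\delta$ in $\C$ avoiding the roots of $\iota P_{j}$. A flat $A_{j}$-bundle on a $(2r-2)$-cycle $y$ gives a family with parameter space $\delta$, and $\hch_{r}(y\times\delta)$ defines a linear map $H_{2r-2}(GL(A_{j}),\Q)\to\C/\Q$. By additivity it vanishes on products, so it factors through the indecomposable quotient $K_{2r-2}(A_{j})_{\Q}$.

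Suppose that $x\in K_{2r-3}(F)$ is represented by a flat bundle $E$ on a cycle $y$. Up to sign and decomposables, $x\cdot\{t-a\}$ is represented by $E\otimes L$ on $y\times S^{1}$, where $L$ has holonomy $t-a$. The degree of $L$ on $S^{1}\times\delta$ is, up to sign, the winding number $\nu$ of $\delta$ about $\iota a$. By multiplicativity, our linear map sends $x\cdot\{t-a\}$ to $\pm\nu\,\hch_{r-1}(\iota x)$.

By (K2) and (K3), the image of $\rho_{j\ast}c$ in $K_{2r-2}(A_{j})_{\Q}$ is $\sum_{a}x_{a}\cdot\{t-a\}$. For a small circle $\delta$ about $\iota a$ we get
\begin{equation*}
\hch_{r-1}(\iota x_{a})=\pm\chi^{1}(c,\iota\rho_{j}\circ\delta).
\end{equation*}
This is real for every $\iota$ by Theorem \ref{real}. As $r-1\geq2$, (K2) gives $x_{a}=0$, as required.

Next we remove the decomposable classes. Choose integers $n_{1},\ldots,n_{2r-2}$ such that
\begin{equation*}
\kappa=\sum_{l}n_{l}\,l\neq0,\qquad\sum_{l}n_{l}\,l^{e}=0\quad(2\leq e\leq2r-2).
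\end{equation*}
Let $M^{\prime}$ be the disjoint union of $2r-2$ copies of $M$. On the $l$-th copy we put the cycle $n_{l}c$ and the representation $\rho_{j}^{\oplus l}$, adding trivial summands as needed. By (K1) the resulting cycle $c^{\prime}$ is zero in $H_{2r-2}(GL(A_{j}),\Q)$ for every $j$. After multiplying the $n_{l}$ by a common integer, it is zero integrally. So there are a finite complex $Y_{j}\supset M^{\prime}$, to which the flat $A_{j}$-bundle extends, and a chain $w_{j}$ in $Y_{j}$ with $\partial w_{j}=c^{\prime}$.

Form $Z$ from the spaces $Y_{j}\times[0,1]$ by gluing $M^{\prime}\times\{1\}$ in the $j$-th space to $M^{\prime}\times\{0\}$ in the next one. Then $Z$ contains $M^{\prime}\times S^{1}$. The boundary of $\sum_{j}w_{j}\times[0,1]$ shows that $c^{\prime}\times S^{1}$ is homologous, up to sign, to
\begin{equation*}
z=\sum_{j}\big(w_{j}\times\{1\}-w_{j+1}\times\{0\}\big).
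\end{equation*}
The $j$-th term is a cycle in $Y_{j}\cup_{M^{\prime}}Y_{j+1}$. This complex carries a flat $F$-bundle, obtained by putting $t=1$ on $Y_{j}$ and $t=0$ on $Y_{j+1}$. Thus $z$ defines a class in $H_{2r-1}(GL(F))$.

For each embedding $\iota$ choose paths from $0$ to $1$ avoiding the roots of $\iota P_{j}$, keeping the given paths for the given embedding. They define a loop $s_{\iota}$ in $R$, and a bundle on $Z$ with a connection that is flat on the slices $Y_{j}\times\{t\}$. The form $\mathrm{ch}_{r}$ of this connection vanishes, so $\hch_{r}$ is a cohomology class on $Z$. Therefore
\begin{equation*}
\kappa\,\chi^{1}(c,s_{\iota})=\hch_{r}(c^{\prime}\times S^{1})=\pm\hch_{r}(\iota z).
\end{equation*}
The left side is real for every $\iota$ by Theorem \ref{real}, and by (\ref{borel}) it vanishes.
\end{proof}

\begin{lemma}
\label{span}The images of the rational loops of $R$ span $H_{1}(\cM,\Q)$.
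\end{lemma}

\begin{proof}
We first show that the rational loops of $\cM$ span this space. Let $\widetilde{\cM}\to\cM$ be the disjoint union of resolutions of the irreducible components, defined over $\Qb$. This map is proper and surjective, so a semialgebraic loop in $\cM$ is a concatenation of images of paths in $\widetilde{\cM}$. At each junction the two end points form a point of $\widetilde{\cM}\times_{\cM}\widetilde{\cM}$, which we may move to an algebraic point.

Let $\widetilde{X}$ be a component of $\widetilde{\cM}$, and $\overline{X}$ a smooth projective compactification. By Theorem \ref{rc} any two algebraic points of $\overline{X}$ lie on a rational curve \cite[IV.3.9]{Ko}, which may be taken over $\Qb$. So each of our paths differs from a rational arc by a loop in $\widetilde{X}$. Since $H_{1}(\overline{X},\Q)=0$, the space $H_{1}(\widetilde{X},\Q)$ is spanned by the meridians of the boundary divisors. A rational curve joining a general point of such a divisor to a point of $\widetilde{X}$ contains a loop representing a positive multiple of the meridian. This proves the first assertion.

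It remains to lift rational loops to $R$. Let $A=\Qb[t,1/P]$ and $\mathbb{K}=\Qb(t)$. A morphism $\mathrm{Spec}\,A\to\cM$ gives a semisimple representation $\rho$ over $\overline{\mathbb{K}}$ with traces in $A$. By Tsen's theorem it is defined over $\mathbb{K}$. The trace form of the semisimple algebra $\mathbb{K}\rho(\Gamma)$ is non-degenerate. Hence $A\rho(\Gamma)$ lies in the $A$-span of the dual of a basis chosen in $\rho(\Gamma)$, and so it is a finite $A$-module. As $A$ is a principal ideal domain, $\rho$ preserves a free $A$-lattice. Thus each arc lifts.

At a junction the two lifts give representations over $\Qb$ with the same semisimplification. Each is joined to a semisimple representation by a morphism $\mathbb{A}^{1}\to R$ that scales the off-diagonal blocks. Two conjugate representations are joined by conjugating with $1-t+tg$, for suitable $g$. These rational arcs lie in one fibre of $\pi$, so they close the loop without changing its image.
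\end{proof}

\begin{theorem}
\label{torsion}For every $G$ and every $p$ of degree $r\geq3$, the map $\chi^{1}$ takes values in a finite subgroup of $\Q/\Z$.
\end{theorem}

\begin{proof}
We use the reduction to $GL_{N}$ and $\mathrm{ch}_{r}$. As $G$ is connected, $H_{1}(R)\to H_{1}(\cR)$ is surjective. Consider $\chi^{1}(c,\cdot)\in H^{1}(R,\C/\Q)$. A multiple of any loop in an orbit lifts to a loop in $G$, and the corresponding family is isomorphic to a constant one. So our class vanishes on every orbit, and by (\ref{leray}) it comes from $\cM$. By Proposition \ref{loop} and Lemma \ref{span} it is zero. Finiteness follows because $H_{2r-2}(M)$ and $H_{1}(R)$ are finitely generated.
\end{proof}

In \cite{CF} the class $\chi^{1}(c,\cdot)$ is realized as the holonomy of a flat connection on a line bundle $\cL_{c}\to\mathcal{F}/\mathcal{G}$. Theorem \ref{torsion} shows that, when $M$ is K\"ahler, a power of $\cL_{c}$ has a nowhere vanishing parallel section.

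\subsection{Groups of low rank}

We return to a general group $G$.

\begin{theorem}
\label{lowrank}Suppose that $p$ is a rational polynomial in integral invariants of degree at most three. Then $\chi^{k}$ takes values in $\Q/\Z$ for every $k<r-1$. In particular this holds for all $p$ if the structure group is $GL_{N}$, $SL_{N}$, $PGL_{N}$ or one of their compact forms, with $N\leq3$.
\end{theorem}

\begin{proof}
We use the multiplicative cohomology of a filtered de Rham complex, as in \cite{Kar}. Consider a family with parameter space a finite complex $S$. Let $\Q(a)_{\mathcal{D}}$ be the smooth Deligne complex $\Q\to\Omega^{0}\to\cdots\to\Omega^{a-1}$ on $S$, with complex valued forms. Let $F^{a}$ be the complex of forms on $M\times S$ of degree at least $a$ along $S$. By the Poincar\'e lemma with parameters, $F^{a}$ is quasi-isomorphic to the inverse image of $\Omega_{S}^{\geq a}$. Hence a character of order $2a$ with curvature in $F^{a}$ defines a class in
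\begin{equation*}
H^{2a}\big(M\times S,\mathrm{Cone}(\Q\oplus F^{a}\to\Omega^{\bullet})[-1]\big)\simeq\bigoplus_{j}H^{j}(M,\Q)\otimes H^{2a-j}(S,\Q(a)_{\mathcal{D}}).
\end{equation*}
Since $F^{a}\wedge F^{b}\subset F^{a+b}$, this construction and the K\"unneth isomorphism respect products.

For $j>a$ we have $H^{2a-j}(S,\Q(a)_{\mathcal{D}})=H^{k}(S,\C/\Q)$, where $k=2a-j-1<a-1$. For the character of an invariant polynomial of degree $a$, the $j$-th component is $\pm\chi^{k}$ modulo $\Q$. This is seen by restricting to the $k$-skeleton of $S$, where $F^{a}=0$. So all the maps $\chi^{k}$ of the polynomial are torsion on $S$ if and only if its components with $j>a$ vanish. This condition is stable under sums and products. It is empty for $a=1$, and it holds for $a=2,3$ by Reznikov's theorem and Theorem \ref{torsion}.
\end{proof}

\section{Particular cases}

\paragraph{Manifolds that are not K\"ahler.}

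Let $B$ be a closed oriented hyperbolic $3$-manifold, and $E$ the flat $SL_{2}(\C)$-bundle given by a lift of its holonomy. On $B\times T^{k}$ consider the family $E\otimes L$, where $L$ runs over the torus of flat unitary line bundles on $T^{k}$. For $p=\mathrm{ch}_{k+2}$, multiplicativity shows that the value of $\chi^{k}$ on the fundamental classes is $\pm\hch_{2}(E)[B]$. Its imaginary part is a non-zero multiple of the volume of $B$. So the K\"ahler condition is needed in Theorem \ref{real} for every $k$, and also in Theorems \ref{torsion} and \ref{lowrank}.

\paragraph{Cohomology jump loci.}

For $G=\C^{\ast}$ the components of the jump loci are translates of subtori (see \cite{Si3} and the references there). In higher rank $\cM$ is not a group, and that statement has no literal analogue. Theorems \ref{tate} and \ref{rc} show that two of its consequences hold for every reductive group: the components are rationally connected, and their cohomology is of Hodge-Tate type.

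\paragraph{Representations of K\"ahler groups.}

By Theorem \ref{rc} and the lifting argument of Lemma \ref{span}, any two points of an irreducible component of $\cM$, for $G=GL_{N}$, are specializations of a single representation $\Gamma\to GL_{N}(\C[t,1/P])$. Theorems \ref{tate}, \ref{count} and \ref{rc} also give obstructions for a finitely presented group to be K\"ahler. For example, no component of a character variety of a K\"ahler group can dominate a curve of positive genus or a K3 surface.

\paragraph{Characters of higher order.}

For $k\geq2$ the analytic step of Reznikov's argument is provided by Theorem \ref{real}. The arithmetic step would follow from Beilinson's conjecture that the real regulator is injective in this range, which is open. In degree one we avoided that conjecture by means of Lemma \ref{span}. We have not proved an analogue of that lemma for $H_{k}(\cM,\Q)$ with $k\geq2$.

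\end{document}
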